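\documentclass{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corl}[theorem]{Corollary}

\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\avg}{\operatorname{avg}}

\title{Null Sets that Quasiconformal Mappings Cannot Stretch, and Semmes' Parametrization Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A quasiconformal map can stretch infinitely only on a set of measure zero. We show that this necessary condition is not sufficient: for every $n \ge 2$ there is a compact null set in $\R^n$ on which no quasiconformal map, of any distortion, has infinite derivative everywhere. In particular, no quasiconformal Jacobian tends to infinity at this set, however slowly. We use the set to answer a question of Semmes in the negative. In every dimension $n \ge 2$ there are chord-arc hypersurfaces in $\R^{n+1}$ with arbitrarily small constant, and with unit normal in VMO, which have no bilipschitz parametrization by $\R^n$.
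\end{abstract}

\tableofcontents

\section{Introduction}
An orientation preserving homeomorphism $f$ of $\R^n$, $n \ge 2$, is $K$-quasiconformal when it belongs to $W^{1,n}_{\text{loc}}$ and
$$K^{-1} |Df|^n \le J_f \le K \ell(Df)^n$$
almost everywhere. Here $J_f$ is the Jacobian, while $|Df|$ and $\ell(Df)$ are the largest and smallest singular values of $Df$. The condition limits how much $f$ can favor one direction over another, but it allows the derivative to be unbounded.

Our subject is the set where the derivative is infinite. Call $E$ a \emph{blow-up set} of $f$ if
$$\lim_{y \to x} \frac{|f(y) - f(x)|}{|y - x|} = \infty \quad \text{for every } x \in E.$$
This happens if $f$ stretches with an exponent $\alpha < 1$ on all small scales at each point of $E$. It also happens if $J_f$ tends to infinity at each point of $E$. Since $f$ is differentiable almost everywhere, a blow-up set has measure zero.

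The possible \emph{size} of planar stretching sets is well understood. Astala, Iwaniec, Prause and Saksman \cite{AIPS} found their maximal Hausdorff dimension, and Hitruhin \cite{Hitruhin} and Bongers \cite{Bongers} built very large examples at that dimension. Much less is known about \emph{which} sets occur. Bongers \cite{Bongers} obtained extremal stretching on an arbitrary countable subset of the disk, and Bongers and Gill \cite{BG} extended this to higher dimensions. Kovalev and Maldonado \cite{KM} constructed Jacobians which are singular on a prescribed set of Hausdorff dimension less than one.

The question is a basic case of the quasiconformal Jacobian problem of David and Semmes \cite{DS, BHS}, which asks for a description of the weights comparable to some $J_f$. Every compact null set is the set where some $A_1$ weight becomes infinite. So if all $A_1$ weights were comparable to Jacobians, then all compact null sets would be blow-up sets, as they are for quasisymmetric maps of the line. After counterexamples of Semmes \cite{S4} and Laakso \cite{Laakso} concerning strong $A_{\infty}$ weights, Bishop \cite{Bishop1} proved the following.

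\begin{theorem}[Bishop]\label{thm:bishop}
There is an $A_1$ weight on $\R^2$ which is not comparable to any quasiconformal Jacobian. There is also an Ahlfors regular surface in $\R^3$ which is quasisymmetrically, but not bilipschitz, equivalent to the plane.
\end{theorem}

This excludes one particular weight, and leaves open whether some other Jacobian blows up on the same set. In \cite{Bishop2}, Bishop constructed a carpet of zero area whose $K$-quasiconformal images contain rectifiable curves when $K$ is close to $1$. That rules out blow-up for these $K$, but he also showed that the curves can be destroyed when $K$ is large. Our first result is a null set which defeats every $K$ and every rate of growth.

\begin{theorem}\label{thm:main1}
For every $n \ge 2$ there is a compact set $E \subset \R^n$ of measure zero which is not a blow-up set of any quasiconformal map. More precisely, for every quasiconformal $f : \R^n \to \R^n$, the points $x \in E$ with
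\begin{equation}\label{eq:finite}
\liminf_{r \to 0} \frac{\diam f(B(x, r))}{r} < \infty
\end{equation}
are dense in $E$.
\end{theorem}

Because no rate is involved, we obtain counterexamples to the Jacobian problem that are as close to constant as we like.

\begin{corl}\label{corl:weights}
For every $n \ge 2$ and $\eps > 0$ there is a weight $w \ge 1$ on $\R^n$, with $A_1$ constant at most $1 + \eps$ and $\log w \in VMO$, such that no quasiconformal map satisfies $J_f \ge c w^t$ almost everywhere for any $c, t > 0$.
\end{corl}

The main application concerns the chord-arc surfaces with small constant of Semmes \cite{S1, S2, S3}. These are the hypersurfaces whose unit normal has small BMO norm, and they are the higher dimensional counterparts of nearly flat chord-arc curves. A chord-arc curve has a bilipschitz parametrization by arclength, and Semmes asked whether the surfaces have bilipschitz parametrizations too. He constructed bi-H\"older ones in all dimensions and quasisymmetric ones in dimension two \cite{S2}. Bilipschitz parametrizations have since been obtained under stronger hypotheses, notably by Toro \cite{T1, T2}, M\"uller and \v{S}ver\'ak \cite{MS}, and David and Toro \cite{DT}. To the best of our knowledge the question itself has remained open. Its answer is negative in every dimension.

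\begin{theorem}\label{thm:main2}
For every $n \ge 2$ and $\eps > 0$ there is an $\eps$-chord-arc surface $\Sigma \subset \R^{n+1}$, with unit normal in $VMO(\Sigma)$, which is quasisymmetrically equivalent to $\R^n$ but is not bilipschitz equivalent to $\R^n$. Moreover, for every $L$ there is a $C^{\infty}$ smooth $\eps$-chord-arc surface with no $L$-bilipschitz parametrization by $\R^n$.
\end{theorem}

The proofs draw on several earlier ideas. Forcing the largest stretch of a map to grow from one scale to the next is the method of Burago and Kleiner \cite{BK} and McMullen \cite{McMullen}. The identities we use for oscillating sequences are those of compensated compactness \cite{Tartar}. Realizing a weight by a wrinkled surface follows Bishop \cite{Bishop1}, and we make the wrinkles with the corrugations of Nash \cite{Nash} and Kuiper \cite{Kuiper}. The new ingredients are a second order inequality for a slightly rounded operator norm (Lemma \ref{lemma:matrix}) and its iteration along a Riesz product.

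Section 2 collects the facts we need about quasiconformal maps and defines chord-arc surfaces. In Section 3 we construct the null set of Theorem \ref{thm:main1}. In Section 4 we show that every compact null set can be stretched if one extra dimension is available, and deduce Theorem \ref{thm:main2} and Corollary \ref{corl:weights}.

\section{Prerequisites}

For matrices, $|M|$ is the operator norm, and $\|M\|$ and $\langle \cdot, \cdot \rangle$ are the Hilbert--Schmidt norm and inner product. For vectors, $v \wedge w$ is the matrix with entries $v_i w_j - v_j w_i$. The open unit ball of $\R^n$ is $\ball$, and $\avg_B$ denotes the mean over $B$. The $A_1$ constant of a weight $w$ is the supremum over balls of $\avg_B w / \operatorname{ess\,inf}_B w$. We measure the stretching of a homeomorphism on a ball $B = B(x, r)$ by
$$\ell_f(B) = \frac 1 r \min_{|y - x| = r} |f(y) - f(x)|.$$
This is continuous in $f$ under locally uniform convergence. If $f$ is differentiable at $x$, it tends to $\ell(Df(x))$ as $r \to 0$.

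We use the following standard facts; see \cite{Vaisala} and Chapters 10 and 11 of \cite{Heinonen}.
\begin{itemize}
\item[(Q1)] The inverse of a $K$-quasiconformal map is $K$-quasiconformal. Such a map preserves null sets and obeys the change of variables formula. At almost every point it is differentiable, with $Df$ invertible and $|Df| \, |(Df)^{-1}| \le K$.
\item[(Q2)] A $K$-quasiconformal map of $\R^n$ is quasisymmetric. In particular, $\diam f(B(x, 2r)) \le C(n, K)\, r\, \ell_f(B(x, r))$. Conversely, an orientation preserving quasisymmetric homeomorphism of $\R^n$ is quasiconformal.
\item[(Q3)] The family $\mathcal{F}_K$ of $K$-quasiconformal maps of $\R^n$ with $f(0) = 0$ and $\ell_f(\ball) = 1$ is compact under locally uniform convergence. Convergence in $\mathcal{F}_K$ implies locally uniform convergence of the inverses.
\item[(Q4)] An embedding $F : \R^n \to \R^{n+1}$ is quasisymmetric if there is a constant $H$ such that $|y - x| \le |z - x|$ implies $|F(y) - F(x)| \le H |F(z) - F(x)|$.
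\end{itemize}

There are several ways to define chord-arc surfaces with small constant. Semmes \cite{S1, S3} showed that for smooth hypersurfaces they agree up to the value of the constant. Since we are constructing counterexamples, we impose all of the usual conditions at once.

\begin{defn}\label{defn:cassc}
Let $\Sigma \subset \R^{n+1}$ be a closed set homeomorphic to $\R^n$. Assume that it coincides with a hyperplane outside a bounded set, and that it is a smooth hypersurface with a continuous unit normal $\nu$ outside a compact set of $\mathcal{H}^n$ measure zero. We call $\Sigma$ an \textbf{$\eps$-chord-arc surface} if the following hold.
\begin{itemize}
\item[(a)] For each $\Delta = \Sigma \cap B(z, \rho)$ with $z \in \Sigma$, there is a unit vector $\nu_{\Delta}$ with
$$\frac{1}{\mathcal{H}^n(\Delta)} \int_{\Delta} |\nu - \nu_{\Delta}| \, d\mathcal{H}^n \le \eps \quad \text{and} \quad \sup_{y \in \Delta} |(y - z) \cdot \nu_{\Delta}| \le \eps \rho.$$
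\item[(b)] For each such $\Delta$, the ratio $\mathcal{H}^n(\Delta) / (|\ball| \rho^n)$ lies in $[1 - \eps, 1 + \eps]$.
\item[(c)] Any $y, z \in \Sigma$ are joined by a curve in $\Sigma$ of length at most $(1 + \eps) |y - z|$.
\end{itemize}
The normal is in $VMO(\Sigma)$ if the mean in (a) can be made to tend to zero with $\rho$, uniformly in $z$.
\end{defn}

\section{Measure Zero}

It is easier to work with the inverse map $\varphi = f^{-1}$. A lower bound for the stretching of $f$ then becomes a convex constraint of the form $|D\varphi| \le g \circ \varphi$. Suppose that we multiply $g$ by a rapidly oscillating factor with mean one. On large scales the constraint becomes tighter, and on the line the loss is comparable to the variance of the factor. We will show that for $K$-quasiconformal maps in higher dimensions, the loss can be made an arbitrarily large multiple of the variance. For this the factor must oscillate in many directions, and the operator norm must be rounded slightly.

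Given an integer $m$ and parameters $p \ge 4$ and $\eta > 0$, put
$$u_i = \left(\cos \frac{\pi i}{m}, \sin \frac{\pi i}{m}, 0, \dots, 0\right), \qquad R(x) = \sum_{i = 1}^m \cos(u_i \cdot x),$$
and
$$\Phi(M) = |M|^p + \eta \|M\|^p.$$
The vectors $u_i \pm u_j$ are nonzero for $1 \le i < j \le m$. The next definition records what survives, in the limit, of the relation between a gradient $M = D\varphi$ and fast phases $t_i = \lambda u_i \cdot \varphi$.

\begin{defn}
Let $M$ be a bounded random $n \times n$ matrix and $t$ a random point of $(\R / 2\pi\Z)^m$, defined on one probability space. The pair is \textbf{compatible} if for all $a \in \Z^m$ and $\zeta \in \R^n$, with $u = \sum_i a_i u_i$, we have
\begin{align}
\E\left[\cos(a \cdot t) \, M^T u\right] &= 0, \label{eq:comp1} \\
\E\left[\cos(a \cdot t) \, (M^T \zeta) \wedge (M^T u)\right] &= 0. \label{eq:comp2}
\end{align}
\end{defn}

\begin{lemma}\label{lemma:matrix}
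Given $K, A \ge 1$ and $0 < \eps < 1$, there are $p$, $\eta$, $m$ and $\kappa_0 > 0$ such that $m \kappa_0 \le 1/2$, $A m \kappa_0^2 \le 1/4$,
\begin{equation}\label{eq:close_norm}
|M|^p \le \Phi(M) \le (1 + \eps) |M|^p \quad \text{for all matrices } M,
\end{equation}
and the following holds. Let $(M, t)$ be compatible, and suppose that $M_0 = \E M$ is invertible with $|M_0| \, |M_0^{-1}| \le K$. If $G > 0$, $0 \le \kappa \le \kappa_0$ and
$$\Phi(M) \le G \Big(1 - \kappa \sum_{i = 1}^m \cos t_i\Big) \quad \text{almost surely},$$
then $\Phi(M_0) \le G (1 - A m \kappa^2)$.
\end{lemma}

Two effects compete here. It is expensive to follow the oscillation in a direction $u_i$ nearly orthogonal to the direction of largest stretch. On the other hand, the map profits by giving more volume to the places where the bound is generous. Both effects have order $\eta^{-1/2}$. Taking $p$ large in terms of $K$ makes the first one win, and taking $\eta$ small then makes the margin as large as we wish.

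\begin{proof}
\textbf{Step 1: the parameters.} Let $p = n (150 K^2)^2$ and choose $\eta$ with
$$\eta n^{p/2} \le \min\{\eps, (22 p A)^{-2}\}.$$
This gives (\ref{eq:close_norm}). For $\omega > 0$ with $\eta \le \omega^2 \le \eta n^{p/2}$, set
$$H_{\omega}(\theta) = \frac{1}{5 (K^2 \theta^2 + n \omega^2 / p)} - \frac{25 K^2}{K^2 \theta^2 + \omega^2}.$$
If $\tau$ is a unit vector, then $\tau \cdot (\cos \alpha, \sin \alpha, 0, \dots, 0) = c \cos(\alpha - \alpha_0)$ with $0 \le c \le 1$. The mean of $(a^2 \cos^2 \alpha + b^2)^{-1}$ over $[0, \pi]$ is $b^{-1} (a^2 + b^2)^{-1/2}$. Therefore
$$\frac 1 {\pi} \int_0^{\pi} H_{\omega}(c \cos(\alpha - \alpha_0)) \, d\alpha \ge \frac{30 K^2 - 25 K^2}{\omega \sqrt{K^2 c^2 + \omega^2}} \ge \frac 3 {\omega}.$$
The Riemann sums converge uniformly in $c$, $\alpha_0$ and $\omega$. We can thus fix $m$ so that, for all unit vectors $\tau$ and all $\omega$ in the range above,
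\begin{equation}\label{eq:choice_m}
\frac 1 m \sum_{i = 1}^m H_{\omega}(\tau \cdot u_i) \ge \frac 2 {\omega} > 22 p A.
\end{equation}
From now on, implied constants depend only on $n, K, A, p, \eta$ and $m$. The case $\kappa = 0$ of the lemma is Jensen's inequality. We assume that the conclusion fails for some $\kappa > 0$, and contradict (\ref{eq:choice_m}) when $\kappa$ is small.

\textbf{Step 2: convexity.} By homogeneity we may take $|M_0| = 1$. Choose unit vectors $e, \tau$ with $M_0 e = \tau$ and $M_0^T \tau = e$. Let $h = \|M_0\| \in [1, \sqrt n]$ and $\omega^2 = \eta h^{p - 2}$. Define a linear form, a positive definite quadratic form, and a remainder by
\begin{align*}
L(X) &= \tau \cdot X e + \omega^2 \langle M_0, X \rangle, \\
q(X) &= |X e|^2 + |X^T \tau|^2 + \omega^2 \|X\|^2 + \frac{p \omega^2}{n} \langle M_0, X \rangle^2, \\
\mathcal{E}(X) &= \frac{\Phi(M_0 + X) - \Phi(M_0)}{p} - L(X).
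\end{align*}
We claim that there is $x_0 = x_0(n, p) > 0$ such that
\begin{equation}\label{eq:convexity}
\mathcal{E}(X) \ge \frac{\omega^2}{2} \|X\|^2 \ \text{ for all } X, \qquad \mathcal{E}(X) \ge \frac{q(X)}{10} \ \text{ for } \|X\| \le x_0.
\end{equation}
Indeed, $|M_0 + X|^p$ is at least the average of $|\tau + Xe|^p$ and $|e + X^T \tau|^p$. Bernoulli's inequality $(1 + s)^{p/2} \ge 1 + ps/2$ then gives
$$\frac{|M_0 + X|^p - 1}{p} \ge \tau \cdot X e + \frac{|Xe|^2 + |X^T \tau|^2}{4}.$$
The same inequality with $s = (2 \langle M_0, X \rangle + \|X\|^2) / h^2$ gives
$$\eta \, \frac{\|M_0 + X\|^p - h^p}{p} \ge \omega^2 \langle M_0, X \rangle + \frac{\omega^2}{2} \|X\|^2.$$
Adding these proves the first half of (\ref{eq:convexity}). For $|s| \le 1/p$, Taylor's theorem improves Bernoulli's inequality by $p^2 s^2 / 32$. For small $X$ we may therefore add
$$\frac{\omega^2 h^2 p s^2}{32} \ge \omega^2 \left(\frac{p}{8n} \langle M_0, X \rangle^2 - C(n, p) \|X\|^3\right)$$
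to the last right hand side, and the second half follows.

\textbf{Step 3: preliminary bounds.} Put
$$X = M - M_0, \qquad r_i = \cos t_i, \qquad \beta_i = \E r_i, \qquad X_i = \E[r_i X],$$
and let $\sigma = \kappa \Phi(M_0) / p$, so that $\kappa / p \le \sigma \le 2 \kappa / p$. We are assuming that $G < \Phi(M_0) / (1 - Am\kappa^2)$. Since $m \kappa \le 1/2$ and $A m \kappa^2 \le 1/4$, this implies
$$\Phi(M) \le \Phi(M_0) \Big(1 - \kappa \sum_i r_i + 2 A m \kappa^2\Big).$$
Hence, almost surely,
\begin{equation}\label{eq:Z}
0 \le \mathcal{E}(X) \le Z := 2 p A m \sigma^2 - L(X) - \sigma \sum_i r_i.
\end{equation}
As $\E X = 0$, we have
\begin{equation}\label{eq:EZ}
\E Z = 2 p A m \sigma^2 - \sigma \sum_i \beta_i.
\end{equation}
Now $|M_0^T u| \ge |u| / K$ for every vector $u$. So (\ref{eq:comp1}) shows that
\begin{equation}\label{eq:cos}
|\E \cos(a \cdot t)| \le K \, \E \|X\| \quad \text{whenever } \sum_i a_i u_i \ne 0.
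\end{equation}
In particular this bounds each $|\beta_i|$. With (\ref{eq:convexity}), (\ref{eq:Z}) and (\ref{eq:EZ}), we find
$$\frac{\omega^2}{2} \E\|X\|^2 \le \E Z \le 2 p A m \sigma^2 + m K \sigma \left(\E \|X\|^2\right)^{1/2}.$$
It follows that
$$\E \|X\|^2 = O(\sigma^2), \qquad \E Z = O(\sigma^2), \qquad X_i = O(\sigma).$$
Applying (\ref{eq:cos}) to the phases $2t_i$ and $t_i \pm t_j$ with $i \ne j$, we also get
\begin{equation}\label{eq:gram}
\E[r_i r_j] = \tfrac 1 2 \delta_{ij} + O(\sigma).
\end{equation}

\textbf{Step 4: the cost in each direction.} Since $Z \ge 0$, we have $|\E[r_i Z]| \le \E Z$. By the definition of $Z$ and (\ref{eq:gram}), this says
\begin{equation}\label{eq:first_order}
L(X_i) = -\frac{\sigma}{2} + O(\sigma^2).
\end{equation}
Let $v_i = M_0^T u_i$ and $\theta_i = |\tau \cdot u_i|$. Then $|v_i| \ge 1/K$ and $|v_i \cdot e| = \theta_i$. Use (\ref{eq:comp2}) with $\zeta = \tau$ and $u = u_i$, noting that $M^T \tau = e + X^T \tau$. The term containing $e$ vanishes by (\ref{eq:comp1}), and what remains is
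$$(X_i^T \tau) \wedge v_i = -\E\left[r_i \, (X^T \tau) \wedge (X^T u_i)\right] = O(\sigma^2).$$
Thus the component of $X_i^T \tau$ orthogonal to $v_i$ is $O(\sigma^2)$, and
$$|\tau \cdot X_i e| = |e \cdot X_i^T \tau| \le K \theta_i |X_i^T \tau| + O(\sigma^2).$$
Insert this in (\ref{eq:first_order}) and apply the Cauchy--Schwarz inequality:
$$\frac{\sigma}{2} - O(\sigma^2) \le K \theta_i |X_i^T \tau| + \omega^2 |\langle M_0, X_i \rangle| \le \left(K^2 \theta_i^2 + \frac{n \omega^2}{p}\right)^{1/2} q(X_i)^{1/2}.$$
For small $\sigma$, we conclude that
\begin{equation}\label{eq:lower}
q(X_i) \ge \frac{\sigma^2}{5 (K^2 \theta_i^2 + n \omega^2 / p)}.
\end{equation}

\textbf{Step 5: the total available.} By (\ref{eq:comp1}), $\beta_i v_i = -X_i^T u_i$. Taking the inner product with $e$ gives $|\beta_i| \theta_i \le |X_i e|$, and taking lengths gives $|\beta_i| \le K \|X_i\|$. Hence $\beta_i^2 (\theta_i^2 + \omega^2 / K^2) \le q(X_i)$, and so
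\begin{equation}\label{eq:bias}
5 \sigma |\beta_i| \le \frac{q(X_i)}{2} + \frac{25 K^2 \sigma^2}{2 (K^2 \theta_i^2 + \omega^2)}.
\end{equation}
Let $X' = X$ where $\|X\| \le x_0$, and $X' = 0$ elsewhere. We have $\E\|X - X'\| \le \E\|X\|^2 / x_0 = O(\sigma^2)$, so $q(\E[r_i X']) = q(X_i) + O(\sigma^3)$. By (\ref{eq:gram}), the Gram matrix of the $r_i$ has norm $\frac 1 2 + O(\sigma)$. Bessel's inequality for the Hilbert norm $q^{1/2}$, followed by (\ref{eq:convexity}) and (\ref{eq:Z}), yields
$$\sum_i q(X_i) \le \left(\tfrac 1 2 + O(\sigma)\right) \E\, q(X') + O(\sigma^3) \le 5 \, \E Z + O(\sigma^3).$$
For small $\sigma$, the right side is at most $11 p A m \sigma^2 + 5 \sigma \sum_i |\beta_i|$ by (\ref{eq:EZ}). Using (\ref{eq:bias}) and absorbing half of the left side, we obtain
$$\sum_i q(X_i) \le 22 p A m \sigma^2 + \sum_i \frac{25 K^2 \sigma^2}{K^2 \theta_i^2 + \omega^2}.$$
Together with (\ref{eq:lower}), this gives $\frac 1 m \sum_i H_{\omega}(\theta_i) \le 22 p A$, contradicting (\ref{eq:choice_m}). The smallness required of $\sigma$ depends only on the parameters of Step 1, and it determines $\kappa_0$.
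\end{proof}

The distortion bound was needed only for the mean matrix $M_0$. This lets us apply the lemma at the points of differentiability of a quasiconformal limit.

\begin{lemma}\label{lemma:homogenization}
Take the parameters of Lemma \ref{lemma:matrix}. Let $g : \R^n \to (0, \infty)$ and $\kappa : \R^n \to [0, \kappa_0]$ be continuous, and let $\lambda_k \to \infty$. Suppose that $K$-quasiconformal maps $\varphi_k$ converge locally uniformly to a $K$-quasiconformal map $\varphi$, and that
$$\Phi(D\varphi_k) \le g(\varphi_k) \big(1 - \kappa(\varphi_k) R(\lambda_k \varphi_k)\big)$$
almost everywhere in an open set $\Omega$. Then almost everywhere in $\Omega$,
$$\Phi(D\varphi) \le g(\varphi) \big(1 - A m \, \kappa(\varphi)^2\big).$$
\end{lemma}

\begin{proof}
By (Q1) it suffices to consider a point $y_0 \in \Omega$ where $\varphi$ is differentiable and $M_0 = D\varphi(y_0)$ satisfies $|M_0| \, |M_0^{-1}| \le K$. Choose $s_k \to 0$ so slowly that $s_k \lambda_k \to \infty$ and $\sup_{B(y_0, 1)} |\varphi_k - \varphi| = o(s_k)$. For $y \in \ball$, set
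$$\psi_k(y) = \frac{\varphi_k(y_0 + s_k y) - \varphi(y_0)}{s_k}, \qquad t^k_i(y) = \lambda_k u_i \cdot \varphi_k(y_0 + s_k y).$$
For large $k$ the maps $\psi_k$ are uniformly Lipschitz, and they converge uniformly to $y \mapsto M_0 y$. Regard $(D\psi_k, t^k \bmod 2\pi)$ as a random variable on $\ball$ with normalized Lebesgue measure. Along a subsequence it converges in distribution to a pair $(M, t)$ with $M$ bounded and $\E M = M_0$. By continuity of $g$ and $\kappa$,
$$\Phi(M) \le g(\varphi(y_0)) \Big(1 - \kappa(\varphi(y_0)) \sum_i \cos t_i\Big) \quad \text{almost surely}.$$

It remains to check compatibility. Fix $a$ and $\zeta$, let $u = \sum_i a_i u_i$, and put
$$b_k = \frac{\sin(a \cdot t^k)}{s_k \lambda_k}, \qquad c_k = \zeta \cdot \psi_k.$$
Then $b_k \to 0$ uniformly, while $\nabla b_k = \cos(a \cdot t^k) D\psi_k^T u$ is bounded. So $\nabla b_k \to 0$ weak-$*$ in $L^{\infty}(\ball)$, which gives (\ref{eq:comp1}). The entries of $\nabla c_k \wedge \nabla b_k$ are also bounded, and they equal $\partial_j (b_k \partial_i c_k) - \partial_i (b_k \partial_j c_k)$ as distributions. They too tend weak-$*$ to zero, which gives (\ref{eq:comp2}). Now apply Lemma \ref{lemma:matrix}.
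\end{proof}

We can now prove a finite form of the main theorem. It says that the stretching on a ball is detected, with almost no loss, by a fixed collection of smaller balls of tiny total volume.

\begin{theorem}\label{thm:finite}
For every $K \ge 1$ and $\delta > 0$ there are finitely many closed balls $B_1, \dots, B_N \subset \ball$, of radii at most $\delta$ and with $|B_1 \cup \dots \cup B_N| \le \delta$, such that every $K$-quasiconformal map of $\R^n$ satisfies
$$\min_{1 \le i \le N} \ell_f(B_i) \le (1 + \delta) \, \ell_f(\ball).$$
\end{theorem}

\begin{proof}
It is enough to consider $f \in \mathcal{F}_K$, and we always write $\varphi = f^{-1}$. Fix $0 < \eps < 1/4$ with $4 \eps |\ball| \le \delta$ and $(1 + \eps)/(1 - 4\eps) \le 1 + \delta$. Choose $A \ge 1$ with $2 (1 - \eps)^A \le \eps$, and take $p, \eta, m, \kappa_0$ from Lemma \ref{lemma:matrix}. Call a positive continuous function $g$ on $\R^n$ \emph{unattainable} if no $f \in \mathcal{F}_K$ satisfies
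\begin{equation}\label{eq:attain}
\Phi(D\varphi) \le (1 - \eps) \, g \circ \varphi \quad \text{almost everywhere in } f(\ball).
\end{equation}
The constant $g_0 = 1$ is unattainable. Indeed, $f(\ball) \supset \ball$, so (\ref{eq:attain}) would make $\varphi$ a strict contraction on $\overline{\ball}$ fixing $0$. But $\ell_f(\ball) = 1$ means that $|\varphi(y)| = 1$ for some $y$ with $|y| = 1$. Our aim is to find an unattainable function which is never much less than $1$ and is very large on most of $\ball$.

\textbf{Step 1: a Riesz product.} Let $\chi : \R \to [0, 1]$ be continuous, equal to $0$ on $(-\infty, 1 - 2\eps]$ and equal to $1$ on $[1 - \eps, \infty)$. Let $0 < \kappa_* \le \min\{\kappa_0, \eps / m\}$ be a small constant, to be fixed in Step 2. Define recursively
$$\kappa_j = \kappa_* \chi(g_{j-1}), \qquad g_{j}(x) = g_{j-1}(x) \, \frac{1 - \kappa_j(x) R(\lambda_j x)}{1 - A m \kappa_j(x)^2} \qquad (j \ge 1).$$
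Nothing changes at points where $g_{j-1} \le 1 - 2\eps$. Elsewhere $g_{j} \ge (1 - 2\eps)(1 - \eps)$. Hence
\begin{equation}\label{eq:floor}
g_j \ge 1 - 3\eps \quad \text{for all } j.
\end{equation}

If $g_{j-1}$ is unattainable, then so is $g_{j}$ for all sufficiently large $\lambda_j$. Otherwise there is a sequence of frequencies tending to infinity, and corresponding maps $f_k \in \mathcal{F}_K$ satisfying (\ref{eq:attain}) with $g = g_j$. By (Q3) we may assume that $f_k \to f \in \mathcal{F}_K$. Any open set compactly contained in $f(\ball)$ lies in $f_k(\ball)$ for large $k$. Apply Lemma \ref{lemma:homogenization} on such sets, with $\kappa = \kappa_j$ and $g = (1 - \eps) g_{j-1} / (1 - A m \kappa_j^2)$. It shows that $f$ satisfies (\ref{eq:attain}) with $g = g_{j-1}$, a contradiction.

\textbf{Step 2: the product is usually large.} For $|\rho| \le m$ and small $s \ge 0$,
$$\left(\frac{1 - A m s^2}{1 - s \rho}\right)^A = 1 + A s \rho + \frac{A(A + 1)}{2} s^2 \rho^2 - A^2 m s^2 + O_{A, m}(s^3).$$
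By the Riemann--Lebesgue lemma, $R(\lambda x) \to 0$ and $R(\lambda x)^2 \to m/2$ weak-$*$ as $\lambda \to \infty$. Also $A(A + 1) m / 4 - A^2 m \le -1/2$. So if $\kappa_*$ is small enough in terms of $A$ and $m$,
$$\limsup_{\lambda_j \to \infty} \ \avg_{\ball} \, g_{j}^{-A} \le \avg_{\ball} \left[g_{j-1}^{-A} \left(1 - \kappa_j^2 / 4\right)\right].$$
Choose $\lambda_1, \lambda_2, \dots$ in turn, so large that every $g_j$ is unattainable and
$$\avg_{\ball} \, g_{j}^{-A} \le \avg_{\ball} \, g_{j-1}^{-A} - \frac 1 4 \avg_{\ball} \left[\kappa_j^2 \, g_{j-1}^{-A}\right] + 2^{-j}.$$
Summing these inequalities gives
\begin{equation}\label{eq:summed}
\avg_{\ball} \, g_j^{-A} \le 2 \ \text{ for all } j, \qquad \sum_{j \ge 1} \avg_{\ball} \left[\kappa_j^2 \, g_{j-1}^{-A}\right] < \infty.
\end{equation}
Put $T = 4 (K / \eps)^{p/n}$. By the first bound in (\ref{eq:summed}) and Chebyshev's inequality, the set $\ball \cap \{g_j < 1 - \eps\}$ has measure at most $\eps |\ball|$. By the second, the measure of $\ball \cap \{1 - \eps \le g_j \le T\}$ tends to zero. We can therefore fix $J$ so that the open set
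$$V = \ball \cap \{g_J < T\}$$
has measure at most $2 \eps |\ball|$.

\textbf{Step 3: a crude bound everywhere else.} Consider the thin slabs
$$N_{\lambda} = \{x \in \ball : \dist(\lambda x_1, \Z) < \eps / 2\}.$$
We claim that for all large $\lambda$, no $f \in \mathcal{F}_K$ satisfies
\begin{equation}\label{eq:on_W}
\Phi(D\varphi) \le 1 - 4\eps \quad \text{almost everywhere in } f(V \cup N_{\lambda}).
\end{equation}
Suppose that maps $f_k$ do so along a sequence $\lambda \to \infty$, and pass to a limit $f \in \mathcal{F}_K$. Since $\Phi$ is convex, the bound passes to the limit on $f(V)$. By (\ref{eq:floor}), we then have $\Phi(D\varphi) \le (1 - \eps) g_J \circ \varphi$ almost everywhere in $f(V)$.

Next, (\ref{eq:on_W}) gives $J_{f_k} \ge 1$ almost everywhere in $N_{\lambda}$. So every closed ball $B \subset \ball$ satisfies
$$|f(B)| \ge \limsup_{k \to \infty} |f_k(B)| \ge \lim_{\lambda \to \infty} |B \cap N_{\lambda}| = \eps |B|.$$
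Thus $J_f \ge \eps$ almost everywhere in $\ball$, and $|D\varphi|^n \le K J_{\varphi} \le K / \eps$ almost everywhere in $f(\ball)$. By (\ref{eq:close_norm}), $\Phi(D\varphi) \le T / 2 \le (1 - \eps) T$ there. Since $g_J \ge T$ on $\ball \setminus V$, the map $f$ satisfies (\ref{eq:attain}) with $g = g_J$. This contradiction proves the claim.

\textbf{Step 4: passing to balls.} Fix $\lambda$ so large that the claim holds and the open set $W = V \cup N_{\lambda}$ has measure at most $4 \eps |\ball| \le \delta$. Let $f \in \mathcal{F}_K$. Since (\ref{eq:on_W}) fails, there is $x \in W$ such that $\varphi$ has an invertible derivative at $f(x)$ with
$$|D\varphi(f(x))| > \left(\frac{1 - 4\eps}{1 + \eps}\right)^{1/p} \ge \frac{1}{1 + \delta}.$$
Then $f$ is differentiable at $x$ and $\ell(Df(x)) < 1 + \delta$. So some closed ball $B \subset W$ centered at $x$, of radius at most $\delta$, has $\ell_f(B) < 1 + \delta$. This strict inequality persists on a neighborhood of $f$ in $\mathcal{F}_K$. By compactness, finitely many balls serve the whole family.
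\end{proof}

The null set is obtained by repeating this inside each ball, with $K$ increasing at every generation.

\begin{proof}[Proof of Theorem \ref{thm:main1}]
We construct finite families $\mathcal{B}_k$ of closed balls, beginning with $\mathcal{B}_0 = \{\overline{\ball}\}$. Given $\mathcal{B}_{k-1}$, apply Theorem \ref{thm:finite} with $K = k$ and $\delta = 2^{-k} / \# \mathcal{B}_{k-1}$. Copy the resulting balls into each member of $\mathcal{B}_{k-1}$ by a translation and dilation, and let $\mathcal{B}_k$ consist of all the copies. Their radii are at most $2^{-k}$, and so is the measure of their union. Therefore
$$E = \bigcap_{k \ge 0} \bigcup_{B \in \mathcal{B}_k} B$$
is a nonempty compact set of measure zero.

Let $f$ be $K$-quasiconformal, and let $U$ be an open set meeting $E$. Then $U$ contains a ball $B_{k_0} \in \mathcal{B}_{k_0}$ for some $k_0 \ge K$. Theorem \ref{thm:finite} provides nested balls $B_k \in \mathcal{B}_k$, $k > k_0$, with
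$$\ell_f(B_k) \le (1 + 2^{-k}) \, \ell_f(B_{k-1}).$$
In particular, $\ell_f(B_k)$ is bounded. The balls shrink to a point $x \in E \cap U$. If $B_k$ has center $x_k$ and radius $\rho_k$, then $B(x, \rho_k) \subset B(x_k, 2\rho_k)$, and (\ref{eq:finite}) follows from (Q2).
\end{proof}

We do not know whether $E$ can be chosen so that (\ref{eq:finite}) holds with an upper limit, or so that every quasiconformal image of $E$ contains a rectifiable curve. Neither is needed below.

\section{Codimension One}

With one more dimension in the target, the obstruction of the last section disappears, because lengths can be increased by wrinkling. We will use the basic step of Nash \cite{Nash} and Kuiper \cite{Kuiper} in the following form. For an immersion $F$, write $G_F = DF^T DF$.

\begin{lemma}\label{lemma:corrugation}
There are constants $s_0, C_0 > 0$ with the following property. Let $F : \R^n \to \R^{n+1}$ be a smooth immersion, and let $a \in C^{\infty}_c(\R^n)$ be nonnegative with $a^2 I \le s_0^2 G_F$. For every $\theta > 0$ and $1 \le i \le n$, there is a smooth immersion $\widetilde F$, equal to $F$ off the support of $a$, with
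$$|\widetilde F - F| \le \theta, \qquad |D\widetilde F - DF| \le C_0 a + \theta, \qquad |G_{\widetilde F} - G_F - a^2 e_i \otimes e_i| \le \theta.$$
\end{lemma}

\begin{proof}
There is a smooth map $\Gamma : [0, s_0] \times \R \to \R^2$, periodic in the second variable, with
$$(1 + \partial_t \Gamma_1)^2 + (\partial_t \Gamma_2)^2 = 1 + s^2, \qquad |\Gamma(s, t)| + |\partial_t \Gamma(s, t)| \le C_0 s;$$
this is the corrugation function of \cite{CDS}. Let $\nu$ be the unit normal of $F$, and let $\xi = DF \, G_F^{-1} e_i$. Then $DF^T \xi = e_i$, and $s = a |\xi| \le s_0$. Set
$$\widetilde F = F + \frac{1}{\lambda |\xi|} \left(\Gamma_1(s, \lambda x_i) \frac{\xi}{|\xi|} + \Gamma_2(s, \lambda x_i) \, \nu\right).$$
Up to a uniform error $O(1/\lambda)$, the derivative changes by
$$\frac{1}{|\xi|} \left(\partial_t \Gamma_1 \frac{\xi}{|\xi|} + \partial_t \Gamma_2 \, \nu\right) \otimes e_i.$$
Hence $G_F$ changes by $|\xi|^{-2} s^2 \, e_i \otimes e_i + O(1/\lambda)$. Now take $\lambda$ large.
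\end{proof}

A wrinkle of slope $\delta_k$ increases lengths by about $\delta_k^2$. We will take $\delta_k \to 0$ with $\sum \delta_k^2 = \infty$, and place successive wrinkles on very thin neighborhoods of a null set. On average, each ball then sees only one generation of wrinkles.

\begin{theorem}\label{thm:embedding}
Let $E \subset \R^n$ be a compact set of measure zero and let $\eps > 0$. There is a quasisymmetric embedding $F : \R^n \to \R^{n+1}$ such that $F(\R^n)$ is an $\eps$-chord-arc surface with normal in VMO, and
\begin{equation}\label{eq:blowup}
\lim_{y \to x} \frac{|F(y) - F(x)|}{|y - x|} = \infty \quad \text{for every } x \in E.
\end{equation}
Furthermore, $F$ is a uniform limit of smooth embeddings $F_k$ whose images are $\eps$-chord-arc surfaces.
\end{theorem}

\begin{proof}
Let $\delta > 0$ be small in terms of $n$ and $\eps$, and put $\delta_k = \delta / \sqrt k$. Constants in this proof depend only on $n$.

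\textbf{Step 1: the construction.} Let $F_0(x) = (x, 0)$, $w_0 = 1$ and $r_0 = \infty$. Suppose that $F_{k-1}$, $w_{k-1}$ and $r_{k-1}$ have been chosen. Since $E$ is compact and null, there is a smooth function $0 \le \chi_k \le 1$, equal to $1$ near $E$, whose support $S_k$ lies within distance $1/k$ of $E$ and satisfies
\begin{equation}\label{eq:thin}
|S_k| \le 4^{-2nk} \, r_{k-1}^n.
\end{equation}
Put
$$a_k = \delta_k \chi_k w_{k-1}, \qquad w_k = (w_{k-1}^2 + a_k^2)^{1/2},$$
so that $1 \le w_k \le 2^k$. Apply Lemma \ref{lemma:corrugation} with $a = a_k$ and very small $\theta$, once for each $i = 1, \dots, n$. We obtain a smooth immersion $F_k$, equal to $F_{k-1}$ off $S_k$, with $|F_k - F_{k-1}| \le 2^{-k}$ and
\begin{align}
|G_{F_k} - w_k^2 I| &\le (1 - 2^{-k}) \delta, \label{eq:metric} \\
|DF_k - DF_{k-1}| + |w_k - w_{k-1}| &\le C \delta_k w_{k-1} \mathbf{1}_{S_k}. \label{eq:increment}
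\end{align}
The lemma is applicable because $\delta$ is small and, by (\ref{eq:metric}) at the previous stage, all the metrics involved are at least $\frac 1 2 w_{k-1}^2 I$. Finally, $DF_k$ and $w_k$ are uniformly continuous. Choose $0 < r_k < \min\{r_{k-1}, 1/k\}$ so that both oscillate by at most $\delta_{k+1}$ on every ball of radius $r_k$.

Let $F = \lim F_k$ and $w = \lim w_k$. Off $E$ these sequences are locally eventually constant, so $F$ is a smooth immersion there. Also $F = F_0$ outside a bounded set.

\textbf{Step 2: affine approximation.} Given $B = B(x, r)$, let $k \ge 1$ satisfy $r_k \le r < r_{k-1}$, and set
$$P_B = DF_{k-1}(x), \qquad \mu_B = w_{k-1}(x) \ge 1.$$
By (\ref{eq:metric}), $|P_B v| = (1 + O(\delta)) \mu_B |v|$ for all $v$. Write $\|h\|_B = (\avg_B |h|^{2n})^{1/2n}$. On $B$, the choice of $r_{k-1}$ and (\ref{eq:increment}) give $|DF_k - P_B| \le C \delta_k \mu_B$. For $j > k$ we have $r \ge r_{j-1}$, so (\ref{eq:thin}) and (\ref{eq:increment}) give
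$$\|DF_j - DF_{j-1}\|_B \le C \delta_j 2^j \left(\frac{|S_j|}{r_{j-1}^n}\right)^{1/2n} \le C \delta_j 2^{-j}.$$
The functions $w_j$ obey the same estimates. Summing, we see that $F \in W^{1, 2n}_{\text{loc}}$ and
\begin{equation}\label{eq:mean_osc}
\|DF - P_B\|_B + \|w - \mu_B\|_B \le C \delta_k \mu_B.
\end{equation}
Morrey's inequality now shows that
\begin{equation}\label{eq:affine}
|F(y) - F(x) - P_B(y - x)| \le C \delta_k \mu_B r \quad \text{for } y \in \overline B.
\end{equation}

In particular, $|F(y) - F(x)| = (1 + O(\delta)) \mu_B r$ when $|y - x| = r$. So $F$ is injective, and being proper, it is a homeomorphism onto the closed set $\Sigma = F(\R^n)$. We also obtain
\begin{equation}\label{eq:weak_qs}
|F(y) - F(x)| \le (1 + C\delta) |F(z) - F(x)| \quad \text{if } |y - x| \le |z - x|,
\end{equation}
so $F$ is quasisymmetric by (Q4). If $x \in E$, then $\mu_B = \prod_{j < k} (1 + \delta_j^2)^{1/2}$, which tends to infinity as $r \to 0$. This proves (\ref{eq:blowup}).

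\textbf{Step 3: the chord-arc conditions.} As a continuous map in $W^{1, 2n}_{\text{loc}}$, $F$ obeys the area formula. In particular $\mathcal{H}^n(F(E)) = 0$. Let $\Delta = \Sigma \cap B(F(x), \rho)$. Choose $r$ with $\min_{|y - x| = r} |F(y) - F(x)| = \rho$, and apply Step 2 to $B = B(x, 2r)$. By (\ref{eq:affine}), $\rho = (1 + O(\delta)) \mu_B r$. Using (\ref{eq:affine}) inside $B$ and (\ref{eq:weak_qs}) outside it, we find
\begin{equation}\label{eq:sandwich}
B(x, (1 - C\delta) r) \subset F^{-1}(\Delta) \subset B(x, (1 + C\delta) r).
\end{equation}
For an $(n+1) \times n$ matrix $P$, let $N(P)$ be the cross product of its columns. The area element of $F$ is $|N(DF)|$, and its unit normal is $\nu \circ F = N(DF) / |N(DF)|$. We have $|N(P_B)| = (1 + O(\delta)) \mu_B^n$. Since $N$ is a homogeneous polynomial of degree $n$, (\ref{eq:mean_osc}) and H\"older's inequality give
\begin{equation}\label{eq:cross}
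\int_B |N(DF) - N(P_B)| \le C \delta_k \mu_B^n r^n.
\end{equation}
With (\ref{eq:sandwich}), this shows that $\mathcal{H}^n(\Delta) = (1 + O(\delta)) |\ball| \rho^n$, which is condition (b).

Set $\nu_{\Delta} = N(P_B) / |N(P_B)|$. Because
$$|N(DF)| \, |\nu \circ F - \nu_{\Delta}| \le 2 |N(DF) - N(P_B)|,$$
the mean of $|\nu - \nu_{\Delta}|$ over $\Delta$ is at most $C \delta_k$ by (\ref{eq:cross}). The flatness bound in (a) follows from (\ref{eq:affine}), since $\nu_{\Delta}$ is orthogonal to the range of $P_B$. Moreover $r \le 2\rho$, so $k \to \infty$ uniformly as $\rho \to 0$. Thus $\nu \in VMO(\Sigma)$.

For (c), take $x \ne y$, and let $r = |x - y|$ and $B = B(x, r)$. Put $\alpha = \delta^{1/n}$. Consider the paths $[x, z] \cup [z, y]$, where $z$ ranges over the $(n-1)$-disk of radius $\alpha r$ centered at $(x + y)/2$ and orthogonal to $y - x$. The map $F$ is absolutely continuous on almost all of them. By polar coordinates about $x$ and $y$, the mean over $z$ of the integral of $|DF - P_B|$ along the path is at most
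$$C \alpha^{1 - n} \int_B |DF(v) - P_B| \left(|v - x|^{1 - n} + |v - y|^{1 - n}\right) dv \le C \alpha^{1 - n} \delta \mu_B r = C \alpha \mu_B r,$$
where we used H\"older's inequality and (\ref{eq:mean_osc}). Each path has length at most $(1 + 2\alpha^2) r$. So the image of one of them has length at most $(1 + C \alpha) |F(x) - F(y)|$. Taking $\delta$ small, we conclude that $\Sigma$ is an $\eps$-chord-arc surface.

Finally, Steps 2 and 3 apply to each $F_l$ as well. One evaluates $P_B$ and $\mu_B$ at stage $\min\{l, k - 1\}$, and writes $\delta$ in place of $\delta_k$ in the estimates. So each $F_l$ is a smooth embedding onto an $\eps$-chord-arc surface.
\end{proof}

The two remaining results follow by applying this construction to the set from Section 3.

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $E$ be the set of Theorem \ref{thm:main1}, let $F$ be given by Theorem \ref{thm:embedding}, and put $\Sigma = F(\R^n)$. Suppose that $h : \R^n \to \Sigma$ is a bilipschitz homeomorphism. Then $f = h^{-1} \circ F$ is a quasisymmetric homeomorphism of $\R^n$. After composing with a reflection if necessary, it is quasiconformal by (Q2). By (\ref{eq:blowup}), $E$ is a blow-up set of $f$, which contradicts Theorem \ref{thm:main1}.

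Now suppose that for some $L$, every one of the smooth surfaces $F_k(\R^n)$ has an $L$-bilipschitz parametrization $h_k$. After a translation of $\R^n$, we may assume that $h_k(0) = F_k(0)$. A subsequence converges locally uniformly to an $L$-bilipschitz map $h$. Its image lies in $\Sigma$, because $F_k \to F$ uniformly. Its image is all of $\Sigma$, because for each $x$ the points $h_k^{-1}(F_k(x))$ stay bounded. We have just shown that no such $h$ exists.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corl:weights}]
Take the same set $E$, and let $w$ be the function from the proof of Theorem \ref{thm:embedding}. On a ball $B$ as in Step 2 of that proof, we have $w \ge w_{k-1} \ge (1 - \delta_k) \mu_B$. On the other hand, $\avg_B w \le (1 + C \delta_k) \mu_B$ by (\ref{eq:mean_osc}). Hence the $A_1$ constant of $w$ is at most $1 + C\delta$. The same bounds show that the mean oscillation of $\log w$ on $B$ is at most $C \delta_k$, so $\log w \in VMO$.

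Each $\chi_k$ equals $1$ near $E$, and $\sum \delta_k^2 = \infty$, so $w(y) \to \infty$ as $\dist(y, E) \to 0$. If a quasiconformal map had $J_f \ge c w^t$, then $|f(B(x, r))| / r^n$ would tend to infinity as $r \to 0$ for every $x \in E$. This contradicts (\ref{eq:finite}).
\end{proof}

\end{document}
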